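\documentclass[11pt]{article}
\usepackage{amsmath, amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\def\CC{{\cal C}} \def\EE{{\cal E}} \def\MM{{\cal M}} \def\RR{{\cal R}}
\def\R{{\mathbb R}} \def\HH{{\mathbb H}} \def\eps{\varepsilon} \def\ent{{\mathfrak s}}
\def\Tr{\mathop{\rm Tr}\nolimits} \def\Op{\mathop{\rm Op}\nolimits}
\def\pf{\noindent{\bf Proof}:\quad} \def\eop{\hfill$\square$\medskip}

\begin{document}

\title{Mean field dynamics of fermions with Coulomb interaction in the semiclassical scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The time-dependent Hartree-Fock equation is derived, in the trace norm and for all times, from the dynamics of $N$ fermions in $\R^3$ with $\hbar\sim N^{-1/3}$. The interaction is the Coulomb potential, of either sign and without cutoff. The initial states may be pure or mixed. They must have nonfreeness $o(N)$ and a classical profile, which needs decay but no regularity. Nothing is assumed about later times. We also derive the Vlasov-Poisson equation, under weaker hypotheses, at a rate that is optimal up to a factor $N^{o(1)}$ when the limiting velocities are bounded. An example shows that Slater closure alone does not imply the trace norm result in this scaling.
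\end{abstract}

\noindent{\bf Mathematical subject codes:} 35Q40, 35Q55, 35Q83, 81V70, 82C10

\section{Introduction}

This article concerns the mean field limit for fermions that interact through the Coulomb potential. Our starting point is the theorem of Bardos, Golse, Gottlieb and Mauser \cite{BGGM} on the equation
\begin{equation}\label{vN}
i\hbar\frac{d}{dt}D_N=[H_N,D_N],\qquad H_N=\sum_{j=1}^N\tfrac12p_j^2+\frac1N\sum_{i<j}V(x_i-x_j).
\end{equation}
For bounded $V$ and fixed $\hbar$, they showed that a factorization property called {\it Slater closure} persists in time, and that the one-body density operator follows the time-dependent Hartree-Fock (TDHF) equation in the trace norm. They suggested that the Coulomb potential might be treated too. Fr\"ohlich and Knowles \cite{FK} did this for Slater determinants; see also \cite{BBPPT,PP}.

The remaining difficulty is one of scale. In a region of unit size, $N$ fermions have wave numbers of order at least $N^{1/3}$, so the two parts of $H_N$ balance when $\hbar\sim N^{-1/3}$. The estimates just cited then cover only times that vanish with $\hbar$. For regular $V$ this scaling is well understood: the Vlasov equation was derived in \cite{NS,Sp}, and the Hartree and TDHF equations in \cite{EESY,BPS,BJPSS}.

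For the Coulomb potential, two results are closest to ours. Porta, Rademacher, Saffirio and Schlein \cite{PRSS} treat Slater determinants, but they must assume $L^p$ bounds on the commutator of $x$ with the TDHF solution throughout the time interval. Chong, Lafleche and Saffirio \cite{CLS} treat regular mixed states. They reach times of order one for $|x|^{-a}$ with $a<1/2$, while for $a=1$ they need a cutoff or times of order $\sqrt\hbar$. The Vlasov-Poisson equation has been obtained with a cutoff \cite{CLL2}, and for monokinetic data \cite{GP}, which the Pauli principle excludes here. Its derivation is listed as open in \cite{CLS}, and we know of no later solution. The corresponding classical problem is also open \cite{NN}.

Theorem~\ref{main} establishes the conclusions of \cite{BGGM} for the Coulomb potential with $\hbar\sim N^{-1/3}$, for all times, under hypotheses on the initial data alone. It rests on Theorem~\ref{vlasov}, which derives the Vlasov-Poisson equation. We compare the particles with the Vlasov solution by a transport plan that leaves badly placed particles unmatched. Only the force on matched particles has to be estimated. These particles have controlled velocities, so the Pauli principle controls their spatial density, and the Coulomb singularity can be integrated against it. Conservation of entropy then turns weak convergence into convergence in the trace norm.

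Several ideas are borrowed. Transport distances for mean field limits go back to Dobrushin \cite{Dob}, and the logarithmic weight on positions comes from \cite{LaP,Iac}. Evolution equations for fermionic Husimi functions were used in \cite{CLL1,CLL2}. A weak-strong estimate for Vlasov-Poisson, in $L^1$ and for regular data, appears in \cite{LS}. Nonfreeness was introduced by Gottlieb and Mauser \cite{GM}. Our proof that it controls Slater closure combines Marton's telescoping argument \cite{Mar,DMTL} with a cancellation in anticommutators of the kind used in \cite{Chr}.

Two limitations should be stated. Our trace norm rate is a small power of $N$. It is weaker than the rates in \cite{BPS,PRSS}, and too coarse to detect the exchange term. Also, for Slater determinants whose weak limit is not an indicator function, we obtain the Vlasov-Poisson limit but leave the trace norm statement open.

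Section~2 introduces the conditions on the initial states, and Section~3 states the theorems. Their proofs occupy Sections~4, 5 and~6. Section~7 is an appendix that constructs initial states and a counterexample.

\section{Fermionic density operators, closure and profiles}

Let $\HH=L^2(\R^3)$ and $\HH_n=\HH^{\otimes n}$. Throughout,
\[
N\ge3,\qquad 2\pi\hbar=N^{-1/3},\qquad \eps=\sqrt\hbar,\qquad p=-i\hbar\nabla .
\]
Any other fixed value of $N\hbar^3$ reduces to this one by rescaling time and the coupling constant. A {\it fermionic density} $D_N$ is a positive operator of trace $1$ on $\HH_N$ with range in the antisymmetric subspace. Its $n$-body partial trace, which has trace $1$, is $D_{N:n}$. We put $\Sigma_n=\sum_\pi{\rm sgn}(\pi)U_\pi$, where the $U_\pi$ permute the factors of $\HH_n$.

Points of phase space are written $z=(q,v)\in\R^6$. A density operator $F$ on $\HH$ is {\it admissible} if $F\le1/N$, and a probability density $f$ on $\R^6$ is admissible if $f\le1$. By the Pauli principle, $D_{N:1}$ is admissible. Set
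\[
\MM(F)=\Tr(|x|^2+|p|^2)F,\qquad \MM(f)=\int|z|^2f .
\]
A sequence $\{D_N\}$ has {\it bounded moments} if $\sup_N\MM(D_{N:1})<\infty$.

Fix a real, even $\varphi_0\in C_c^\infty(\{|x|<1\})$ of unit $L^2$ norm, and define
\[
\varphi(x)=\eps^{-3/2}\varphi_0(x/\eps),\qquad \varphi_z(x)=\varphi(x-q)e^{iv\cdot x/\hbar}.
\]
Then $N\int|\varphi_z\rangle\langle\varphi_z|\,dz=I$. For $Z=(z_1,\dots,z_n)$ let $\varphi_Z=\varphi_{z_1}\otimes\cdots\otimes\varphi_{z_n}$. The Husimi function of an operator $A$ on $\HH_n$, and the quantization of a function $f$, are
\[
\widetilde A(Z)=N^n\langle\varphi_Z,A\varphi_Z\rangle,\qquad \Op f=\int f(z)\,|\varphi_z\rangle\langle\varphi_z|\,dz .
\]
These maps are contractions between the trace class and $L^1$. They preserve admissibility and increase $\MM$ by at most $C\hbar$. Partial traces of $A$ correspond to marginals of $\widetilde A$. Moreover $\widetilde{\Op f}=f*k_\eps$, where $k_\eps=\eps^{-6}k(\cdot/\eps)$ for a fixed probability density $k$ in the Schwartz class.

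Let $\ent(u)=-u\log u-(1-u)\log(1-u)$, and put
\[
\sigma(F)=\frac1N\Tr\ent(NF),\qquad \sigma(f)=\int\ent(f).
\]
These are finite when $\MM$ is finite, by (\ref{holder}) below. With $S(D)=-\Tr D\log D$, the {\it nonfreeness} of $D_N$ is
\[
\CC(D_N)=N\sigma(D_{N:1})-S(D_N).
\]
It is nonnegative by subadditivity of entropy, and it vanishes for Slater determinants.

\begin{definition}
A sequence $\{D_N\}$ of fermionic densities has
\begin{itemize}
\item {\bf Slater closure} \cite{BGGM} if $\|D_{N:n}-D_{N:1}^{\otimes n}\Sigma_n\|_{tr}\to0$ for every $n$;
\item {\bf entropic closure} if $\CC(D_N)/N\to0$;
\item {\bf profile} $f$ if $\|D_{N:1}-\Op f\|_{tr}\to0$;
\item {\bf weak profile} $f$ if $\widetilde D_{N:1}\to f$ weakly as probability measures.
\end{itemize}
\end{definition}

\begin{proposition}\label{closure}
If $\{D_N\}$ has bounded moments, then
\[
\big\|D_{N:n}-D_{N:1}^{\otimes n}\Sigma_n\big\|_{tr}\le C_n\Big(\frac{1+\CC(D_N)}N\Big)^{1/(12n)},
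\]
where $C_n$ depends only on $n$ and the moment bound. In particular, entropic closure implies Slater closure.
\end{proposition}

\begin{proposition}\label{examples}
Let $f$ be admissible, with $\MM(f)<\infty$.

{\rm(a)} There is a sequence with bounded moments, entropic closure and profile $f$.

{\rm(b)} If $f$ is an indicator function, then every sequence with bounded moments and weak profile $f$ has entropic closure and profile $f$.
\end{proposition}

These are proved in Sections~5 and~7. Part (b) covers Slater determinants with bounded moments that satisfy the usual conditions $\|[x,D_{N:1}]\|_{tr}+\|[p,D_{N:1}]\|_{tr}\le C\hbar$ of \cite{BPS}. Indeed, their Wigner functions have unit $L^2$ norm and are equicontinuous in $L^2$ under translations. Any weak profile therefore satisfies $\int f^2=1$, and so is an indicator function.

\section{The time-dependent Hartree-Fock equation}

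From now on $V(x)=\kappa/|x|$ with $\kappa\in\R$, and $K(x)=\kappa x/|x|^3$. The TDHF equation is
\begin{equation}\label{HF}
i\hbar\frac d{dt}F=\big[\tfrac12p^2,F\big]+\big[V_{12},F^{\otimes2}\Sigma_2\big]_{:1},
\end{equation}
where $V_{12}=V(x_1-x_2)$. For data of finite kinetic energy it has a unique global mild solution in the energy space. This solution conserves $\frac12\Tr p^2F+\frac12\Tr V_{12}F^{\otimes2}\Sigma_2$, and $F(t)$ is unitarily equivalent to $F(0)$ \cite{BDF,BSS}.

The classical counterpart of (\ref{HF}) is the Vlasov-Poisson equation
\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_qf+E\cdot\nabla_vf=0,\qquad E=K*\rho_f,\qquad\rho_f=\int f\,dv .
\end{equation}
We take an admissible initial value $f_0$ such that
\begin{equation}\label{H}
f_0\le C(1+|v|)^{-10},\qquad\int(|q|^2+|v|^7)f_0<\infty .
\end{equation}
By Lions and Perthame \cite{LP}, there is then a global solution with $\rho_f$ bounded on finite time intervals, and by Loeper \cite{Loe} it is the only such solution. Its field is bounded, continuous and log-Lipschitz in $q$. Hence $f(t)=f_0\circ\Phi_t^{-1}$, where $\Phi_t$ is the measure preserving flow of $(v,E)$.

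Fix $T>0$. Velocities change by a bounded amount on $[0,T]$, so on this interval $\MM(f(t))\le C$ and
\begin{equation}\label{tail}
\int_{|v|\ge L}f(t,q,v)\,dv\le C(1+L)^{-7}\qquad(L\ge0).
\end{equation}
Constants $C$ may depend on $T,\kappa,f_0,\varphi_0$, and on a moment bound when one is assumed. They never depend on $N$, or on the parameters $R$ and $\delta$ below.

\begin{theorem}\label{main}
Let $f_0$ be admissible and satisfy {\rm(\ref{H})}. Let $D_N(t)$ solve {\rm(\ref{vN})}, and let $F^{(N)}(t)$ solve {\rm(\ref{HF})} with $F^{(N)}(0)=D_{N:1}(0)$. Suppose that $\{D_N(0)\}$ has bounded moments, entropic closure and profile $f_0$.

Then, for every $t>0$, the sequence $\{D_N(t)\}$ has entropic closure, Slater closure and profile $f(t)$. For every $T$,
\begin{equation}\label{concl}
\lim_{N\to\infty}\ \sup_{0\le t\le T}\big\|D_{N:1}(t)-F^{(N)}(t)\big\|_{tr}=0 .
\end{equation}
Suppose in addition that, for some $\gamma\in(0,1]$,
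\[
\frac{\CC(D_N(0))}N+\|D_{N:1}(0)-\Op f_0\|_{tr}\le CN^{-\gamma},\qquad\|f_0(\cdot+w)-f_0\|_1\le C|w|^\gamma .
\]
Then the supremum in {\rm(\ref{concl})} is $O(N^{-\gamma'})$, where $\gamma'>0$ depends only on $\gamma$.
\end{theorem}

Proposition~\ref{counter} shows that ``entropic closure'' cannot be weakened here to ``Slater closure'', nor ``profile'' to ``weak profile''.

To state the second theorem, let $d$ be the transport distance between probability measures on $\R^6$ with cost $\min(1,|q-q'|+|v-v'|)$. It metrizes weak convergence. For $Z\in\R^{6N}$ put $\mu_Z=\frac1N\sum_j\delta_{z_j}$, and define
\[
d_N(t)=\int d(\mu_Z,f(t))\,\widetilde D_N(t,Z)\,dZ,\qquad\tau_R=\int_{|v|>R}f_0 .
\]

\begin{theorem}\label{vlasov}
Let $f_0$ be admissible and satisfy {\rm(\ref{H})}, and let $D_N(0)$ be any fermionic density. If $R\ge1$ and
\[
\delta:=d_N(0)+R^3N^{-1/6}\log N+\tau_R\le1/e,
\]
then
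\begin{equation}\label{rate}
\sup_{0\le t\le T}d_N(t)\le\delta\,e^{C\sqrt{\log(1/\delta)}} .
\end{equation}
The same statement holds with $d(\widetilde F(t),f(t))$ in place of $d_N(t)$, for solutions of {\rm(\ref{HF})} with $F(0)$ admissible and $\MM(F(0))$ bounded.

In particular, if $\{D_N(0)\}$ has Slater closure and weak profile $f_0$, then $\widetilde D_{N:n}(t)\to f(t)^{\otimes n}$ weakly for all $n$ and all $t>0$.
\end{theorem}

Since $f\le1$, balls of radius $cN^{-1/6}$ about $N$ points contain at most half the mass of $f$. Thus $d_N(t)\ge cN^{-1/6}$ for every state and every $t$. If $f_0$ has bounded support in $v$, then (\ref{rate}) gives $d_N(t)\le N^{o(1)}d_N(0)$, so the optimal exponent $1/6$ is preserved by the evolution. Some condition on $f_0$ beyond moments is to be expected, because bounded data with all velocity moments can have two solutions \cite{HWX}.

\section{Two Liouville equations, and their distance from the Vlasov solution}

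We shall write both quantum evolutions as perturbations of one classical equation on $\R^{6N}$. Put
\[
K_\eps(w)=\frac{\kappa w}{\max(|w|,\eps)^3},\qquad E_Z(q)=\frac1N\sum_{j=1}^NK_\eps(q-q_j).
\]
This regularization is used only for comparison. The quantum equations keep the full potential.

Let $A$ be a density operator on $\HH_n$ of finite kinetic energy. Differentiation of $\varphi_Z$ gives $(i\hbar)^{-1}[p_j,B]^\sim=-\nabla_{q_j}\widetilde B$. Taking $B=\frac12(p_jA+Ap_j)$, we find
\begin{equation}\label{kin}
\frac1{i\hbar}\big[\tfrac12p_j^2,A\big]^\sim=-\nabla_{q_j}\cdot\big(v_j\widetilde A+Y_j[A]\big),
\end{equation}
where $Y_j[A]=N^n\,{\rm Re}\,\langle(p_j-v_j)\varphi_Z,A\varphi_Z\rangle$. The vector $(p-v)\varphi_z$ is $\eps$ times a coherent state built from $-i\nabla\varphi_0$. So the Cauchy-Schwarz inequality gives
\begin{equation}\label{Y}
\|Y_j[A]\|_1\le C\eps .
\end{equation}

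For the interaction we use the identity
\[
V(y)-V(y')=-(y-y')\cdot G(y,y'),\qquad G(y,y')=\frac{\kappa\,(y+y')}{|y|\,|y'|\,(|y|+|y'|)} .
\]
Note that $G(w,w)=K(w)$. With $\alpha_s(y)=e^{-s|y|}y/|y|$ and $\beta_s(y)=e^{-s|y|}/|y|$, we also have
\begin{equation}\label{laplace}
G(y,y')=\kappa\int_0^\infty\big(\alpha_s(y)\beta_s(y')+\beta_s(y)\alpha_s(y')\big)\,ds .
\end{equation}
Let $J_{ij}[A]$ be the Husimi function of the kernel of $A$ multiplied by $G(x_i-x_j,x_i'-x_j')$. Then $J_{ji}=-J_{ij}$. The operator $\nabla_{v_i}-\nabla_{v_j}$ multiplies $\overline{\varphi_Z(x)}\varphi_Z(x')$ by $(y-y')/(i\hbar)$, where $y=x_i-x_j$. Therefore
\begin{equation}\label{pot}
\frac1{i\hbar}[V_{ij},A]^\sim=-\nabla_{v_i}\cdot J_{ij}[A]-\nabla_{v_j}\cdot J_{ji}[A].
\end{equation}
Suppose that $y$ has a bounded probability density in the state $A$. Then $J_{ij}[A]\in L^1$, since (\ref{laplace}) gives
\[
\|J_{ij}[A]\|_1\le C\int_0^\infty\big(\Tr|\alpha_s|^2A\ \Tr\beta_s^2A\big)^{1/2}ds<\infty .
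\]
We define the error in the force by $\EE_{ij}[A]=J_{ij}[A]-K_\eps(q_i-q_j)\widetilde A$.

Two probability densities $m(t)$ on $\R^{6N}$ will be treated together:
\begin{itemize}
\item[(A)] $m=\widetilde D_N$, where $D_N(0)$ has finite rank and its range lies in $H^2(\R^{3N})$, the domain of $H_N$;
\item[(B)] $m=\widetilde F^{\otimes N}$, where $F$ is a solution of (\ref{HF}) as in Theorem~\ref{vlasov}.
\end{itemize}

\begin{proposition}\label{liouville}
In both cases, in the sense of distributions,
\begin{equation}\label{Li}
\partial_tm+\sum_j\nabla_{q_j}\cdot(v_jm+Y_j)+\sum_j\nabla_{v_j}\cdot\big(E_Z(q_j)m+\EE_j\big)=\sum_j\RR_j .
\end{equation}
The functions $v_jm,Y_j,\EE_j,\RR_j$ belong to $L^\infty(0,T;L^1)$, and $\int\RR_j\,dz_j=0$. In case {\rm(A)},
\[
Y_j=Y_j[D_N],\qquad\EE_j=\frac1N\sum_{i\ne j}\EE_{ji}[D_N],\qquad\RR_j=0 .
\]
In case {\rm(B)}, let $m_j=\prod_{i\ne j}\widetilde F(z_i)$, and let $X$ have kernel $V(x-x')F(x,x')$. Then
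\begin{gather*}
Y_j=m_j\,Y_1[F](z_j),\qquad\RR_j=\frac i\hbar\,m_j\,[X,F]^\sim(z_j),\\
\EE_j=m_j\int\EE_{12}[F\otimes F](z_j,z)\,dz+(K_\eps*\rho_{\widetilde F}-E_Z)(q_j)\,m .
\end{gather*}
\end{proposition}

\pf In case (A), add up (\ref{kin}) and (\ref{pot}). The density of $x_i-x_j$ is bounded because $H^2(\R^3)\subset L^\infty$.

In case (B), the interaction term in (\ref{HF}) is $[V_{12},F\otimes F]_{:1}-[X,F]$. Apply (\ref{pot}) to $F\otimes F$, integrate over $z_2$, and use the product rule. The spatial density of $F$ lies in $L^1\cap L^3\subset L^2$ by Sobolev's inequality, so the density of $x_1-x_2$ is again bounded. Finally, $X$ is Hilbert-Schmidt by Hardy's inequality, so $[X,F]$ is trace class with trace zero. \eop

Next we construct a test function for (\ref{Li}). Fix $R\ge1$ and $\delta\in[\eps,1/e]$, and put $\lambda=\sqrt{\log(1/\delta)}\ge1$. Let $f^R(t)=(f_01_{|v|\le R})\circ\Phi_t^{-1}$, and define
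\begin{equation}\label{W}
W(t,Z)=\min_\pi\Big\{1-|\pi|+\int\big(\lambda|q-q'|+|v-v'|\big)\,d\pi(z,z')\Big\}.
\end{equation}
Here $\pi$ ranges over positive measures whose marginals are at most $\mu_Z$ and $f^R(t)$ respectively, and $|\pi|$ is the total mass. The minimum exists by compactness. We choose a minimizer concentrated on $\{\lambda|q-q'|+|v-v'|<1\}$, since deleting the rest of $\pi$ does not raise the cost. Completing $\pi$ to a coupling, and conversely restricting a coupling, gives
\begin{equation}\label{Wd}
d(\mu_Z,f(t))\le W(t,Z)\le\lambda\,d(\mu_Z,f(t))+\tau_R .
\end{equation}

Write $\pi=\sum_j\delta_{z_j}\otimes\pi_j$ with $|\pi_j|\le1/N$. By moving $z_j$, deleting $\pi_j$, or transporting the $\pi_j$ with the flow, we see the following. The function $W$ is Lipschitz in $(t,Z)$, with $|\nabla_{q_j}W|\le\lambda/N$ and $|\nabla_{v_j}W|\le1/N$. Its oscillation in $z_j$ is at most $1/N$. It does not depend on $z_j$ in the region $|v_j|>R+C$, because $f^R$ has no mass within distance $1$ of that region.

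Let ${\cal L}=\partial_t+\sum_j(v_j\cdot\nabla_{q_j}+E_Z(q_j)\cdot\nabla_{v_j})$. Move each $z_j$ with velocity $(v_j,E_Z(q_j))$, and each $z'$ with the Vlasov flow. This produces a competitor in (\ref{W}) at a slightly later time. Hence, at every point where $W$ is differentiable,
\begin{equation}\label{LW}
{\cal L}W\le\int\big(\lambda|v-v'|+|E_Z(q)-E(t,q')|\big)\,d\pi .
\end{equation}

All the functions in (\ref{Li}) are integrable. We may therefore test that equation against $W$, by truncation and mollification, and obtain
\begin{equation}\label{master}
\frac d{dt}\int Wm\le\int({\cal L}W)\,m+{\rm Err},
\end{equation}
where
\[
{\rm Err}=\max_j\Big(\lambda\|Y_j\|_1+\|1_{|v_j|\le R+C}\,\EE_j\|_1+\|\RR_j\|_1\Big).
\]
The restriction on $v_j$ in the middle term is what allows the Pauli principle to be used.

\section{Error estimates}

We need a conditional form of the Pauli principle. Let $A$ be either a fermionic density on $\HH_N$, or $F\otimes F$ with $F$ admissible. Trace out $x_3,x_4,\dots$ and restrict the kernel to $x_2=x_2'$. For almost every $x_2$ this gives a positive operator $A(x_2)$ in the first variable. Its trace $\rho(x_2)$ is the probability density of $x_2$, and
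\begin{equation}\label{pauli}
A(x_2)\le\frac2N\,\rho(x_2)\,I .
\end{equation}
For $F\otimes F$ this is immediate. For a fermionic density it holds with the constant $1/(N-1)$, because a wavefunction with $x_2$ frozen is antisymmetric in its other $N-1$ variables.

\begin{lemma}\label{moments}
A bound on $\MM(D_{N:1}(0))$, or on $\MM(F(0))$ with $F(0)$ admissible, gives a bound on the same quantity on $[0,T]$, uniformly in $N$.
\end{lemma}

\pf For a density operator $B\le2/N$, the Lieb-Thirring inequality \cite{LT} reads $\int\rho_B^{5/3}\le C\Tr p^2B$. Splitting the integral at a suitable radius, we get
\[
\sup_y\int\frac{\rho_B(x)}{|x-y|}\,dx\le C\Big(\int\rho_B^{5/3}\Big)^{1/2}\le C(\Tr p^2B)^{1/2}.
\]
Apply this to $A(x_2)/\rho(x_2)$ and average over $x_2$. The result is $\Tr|V_{12}|A\le C(\Tr p_1^2A)^{1/2}$. The diagonal of $F^{\otimes2}\Sigma_2$ lies between $0$ and that of $F^{\otimes2}$. Conservation of energy therefore bounds the kinetic energy per particle in both evolutions.

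Since $V_{12}$ commutes with $x_1$, both evolutions satisfy $\frac d{dt}\langle|x|^2\rangle=\langle x\cdot p+p\cdot x\rangle$. This is at most $\MM$, and Gronwall's inequality finishes the proof. \eop

\begin{lemma}\label{current}
For $A$ as in {\rm(\ref{pauli})} and $R\ge1$,
\[
\int_{|v_1|\le R}|\EE_{12}[A]|\,dZ\le CR^3\eps\log N .
\]
\end{lemma}

\pf For a function $\alpha$ of $y=x_1-x_2$, let $P_\alpha(w)$ be the integral of $(\alpha A\bar\alpha)^\sim$ over $|v_1|\le R$ and all the other variables, with $q_1-q_2=w$ held fixed.

Integration over $z_3,z_4,\dots$ takes a partial trace, and integration over $v_2$ sets $x_2=x_2'$. With $u=\bar\alpha(\cdot-x_2)\varphi_{z_1}$, these integrations give
\begin{multline*}
N\int\varphi(x_2-q_2)^2\langle u,A(x_2)u\rangle\,dx_2\\
\le2\iint\varphi(x_1-q_1)^2\varphi(x_2-q_2)^2|\alpha(x_1-x_2)|^2\rho(x_2)\,dx_1dx_2 ,
\end{multline*}
by (\ref{pauli}). Put $q_1=q_2+w$ and integrate over $q_2$ and $v_1$. We obtain the first of the bounds
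\begin{equation}\label{P}
P_\alpha(w)\le CR^3\eps^{-3}\int_{|y-w|\le2\eps}|\alpha(y)|^2dy,\qquad\int P_\alpha(w)\,dw\le\|\alpha\|_\infty^2 .
\end{equation}
The second follows from $\Tr\alpha A\bar\alpha\le\|\alpha\|_\infty^2$.

At separation $w$, the function $\EE_{12}[A]$ involves only the values of $G(y,y')-K_\eps(w)$ for $|y-w|,|y'-w|\le2\eps$. By Cauchy-Schwarz, a term $\alpha(y)\overline{\beta(y')}$ in a decomposition of this kernel contributes at most $(P_\alpha P_\beta)^{1/2}(w)$.

For $|w|\le8\eps$ we use (\ref{laplace}). The $L^2$ norms of $\alpha_s$ and $\beta_s$ on $\{|y|\le10\eps\}$ are at most $C\min(\eps,1/s)^{3/2}$ and $C\min(\eps,1/s)^{1/2}$. So $G$ contributes at most
\[
CR^3\int_{|w|\le8\eps}\eps^{-3}\,dw\int_0^\infty\min(\eps,1/s)^2\,ds\le CR^3\eps .
\]
The term $K_\eps(w)$ contributes at most $CR^3\eps$ as well, since $P_1\le CR^3$.

For $|w|>8\eps$, consider $G(w+\eps\xi,w+\eps\xi')-K(w)$ on $|\xi|,|\xi'|\le3$. This function and each of its derivatives is $O(\eps|w|^{-3})$. Multiply it by a cutoff equal to $1$ on $|\xi|,|\xi'|\le2$, and expand in a Fourier series on $[-\pi,\pi]^6$. With $e_k(y)=e^{ik\cdot y/\eps}$, on the relevant set we get
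\[
G(y,y')-K(w)=\sum_{k,l}c_{kl}(w)\,e_k(y)\overline{e_l(y')},\qquad|c_{kl}(w)|\le\frac{C\eps|w|^{-3}}{(1+|k|+|l|)^7}.
\]
The two bounds (\ref{P}), used for $|w|\le1$ and $|w|>1$ respectively, give
\[
\int_{|w|>8\eps}|w|^{-3}P_{e_k}(w)\,dw\le CR^3\log N
\]
uniformly in $k$. Summation over $k,l\in{\mathbb Z}^3$ completes the proof. \eop

\begin{lemma}\label{err}
In cases {\rm(A)} and {\rm(B)}, ${\rm Err}\le C(\lambda\eps+R^3\eps\log N)$.
\end{lemma}

\pf Case (A) follows from (\ref{Y}) and Lemma~\ref{current}. Case (B) has two more terms. By independence, the second part of $\EE_j$ has $L^1$ norm at most $C\|K_\eps\|_\infty N^{-1/2}\le C\eps$. Hardy's inequality and $F\le1/N$ give
\[
\|X\|_{HS}^2\le C\hbar^{-2}\Tr p^2F^2\le C\hbar^{-2}N^{-1}\Tr p^2F,\qquad\|F\|_{HS}^2\le N^{-1}.
\]
By Lemma~\ref{moments}, $\|\RR_j\|_1\le2\hbar^{-1}\|X\|_{HS}\|F\|_{HS}\le C\hbar^{-2}N^{-1}\le C\hbar$. \eop

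We turn to the first term on the right of (\ref{master}). Tile $\R^6$ by boxes of side $\eps$ in position and side $1$ in velocity. Call $Z$ {\it regular} if $\mu_Z(B)\le e^2\eps^3$ for every box $B$. A regular $Z$ satisfies
\begin{equation}\label{reg}
\mu_Z\{|q-y|\le r,\ |v|\le L\}\le Cr^3L^3\qquad(y\in\R^3,\ r\ge\eps,\ L\ge1).
\end{equation}

\begin{lemma}\label{regular}
Under $m(t)$, the probability that $Z$ is not regular is at most $\eps^{-3}e^{-c\sqrt N}$.
\end{lemma}

\pf The marginals of $m$ satisfy
\[
\frac{N!}{(N-k)!}\,m^{(k)}(z_1,\dots,z_k)\le N^km^{(1)}(z_1).
\]
In case (B) this follows from $\widetilde F\le1$. In case (A) the left side is $N^k$ times the expectation of $a_1^*\cdots a_k^*a_k\cdots a_1$, where $a_i$ annihilates $\varphi_{z_i}$ and has norm $1$. That expectation is at most $\langle a_1^*a_1\rangle=m^{(1)}(z_1)$.

It follows that a box $B$ contains $k$ or more points with probability at most $N^k\eps^{3(k-1)}m^{(1)}(B)/k!$. Take $k=\lceil e^2N\eps^3\rceil\ge c\sqrt N$ and sum over $B$. The sum is $\eps^{-3}(N\eps^3)^k/k!\le\eps^{-3}e^{-k}$. \eop

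\begin{lemma}\label{force}
Let $Z$ be regular. Let $\pi$ have marginals at most $\mu_Z$ and $f(t)$, and be concentrated on $\{|q-q'|\le1,\ |v-v'|\le1\}$. Then
\[
\int|E_Z(q)-E(t,q')|\,d\pi\le C(1-|\pi|)+C\lambda^2\Big(\delta+\int|q-q'|\,d\pi\Big).
\]
\end{lemma}

\pf For $\eps\le s\le1$, let $\pi^s$ be the restriction of $\pi$ to $\{|q-q'|\le s\}$. Fix $y\in\R^3$. We first estimate the $\pi^s$ mass of $\{|q-y|\le r\}$.

If $r\ge s$, this mass is at most $Cr^3$, because $|q'-y|\le2r$ and $\rho_f$ is bounded. If $\eps\le r\le s$, we distinguish $|v|\le L+1$ from $|v|>L+1$. In the second case $|v'|>L$ and $|q'-y|\le2s$. So (\ref{reg}) and (\ref{tail}), with $L=(s/r)^{3/10}$, give
\[
\pi^s\{|q-y|\le r\}\le C(r^3L^3+s^3L^{-7})\le Cr^{21/10}s^{9/10}.
\]
Summing over dyadic values of $r\ge\eps$, we obtain
\begin{equation}\label{near}
\int_{|q-y|\le6s}|K_\eps(q-y)|\,d\pi^s\le Cs .
\end{equation}
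The same bound holds with $q'$ in place of $q$, since $\rho_f$ is bounded. Taking $s=1$, we deduce that
\begin{equation}\label{whole}
\sup_y\int\big(|K_\eps(q-y)|+|K_\eps(q'-y)|\big)\,d\pi\le C .
\end{equation}

Since $\|K-K_\eps\|_1\le C\eps$, we may replace $E$ by $K_\eps*\rho_f$ at a cost $C\eps\le C\delta$. Split each of the two sources $\mu_Z$ and $f$ into a marginal of $\pi$ and a remainder of mass $1-|\pi|$. By (\ref{whole}), the remainders contribute at most $C(1-|\pi|)$. Writing only the position variables, what is left is at most
\[
\iint|K_\eps(q-y)-K_\eps(q'-y')|\,d\pi(q,q')\,d\pi(y,y').
\]

The integrand is symmetric in the two pairs. At the price of a factor $2$, we may restrict the integral to $|q-q'|\le|y-y'|$. Fix $(y,y')$, put $s=\max(|y-y'|,\delta)$, and integrate against $\pi^s(q,q')$.

Where $|q'-y'|\ge4s$, the integrand is at most $Cs|q'-y'|^{-3}$. As $\rho_f\in L^1\cap L^\infty$, this region contributes at most $Cs\log(1/\delta)$. Where $|q'-y'|<4s$, we have $|q-y|<6s$, and (\ref{near}) bounds the contribution of each of the two kernels by $Cs$. Integration in $(y,y')$ proves the lemma. \eop

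The next lemma passes from weak convergence to the trace norm. For admissible $F$ and $f$, put
\[
\Delta(F,f)=\int\|(NF-f(z))\varphi_z\|^2dz=N\Tr F^2-2\int f\widetilde F+\int f^2 .
\]

\begin{lemma}\label{entropy}
Let $F$ and $f$ be admissible, with $\MM(F),\MM(f)\le C$, and write $\Delta=\Delta(F,f)$. Then
\begin{gather}
\Delta\le\|F-\Op f\|_{tr}+\|f-f*k_\eps\|_1,\label{e1}\\
\|F-\Op f\|_{tr}\le C\Delta^{1/8},\qquad|\sigma(F)-\sigma(f)|\le C\Delta^{1/10}.\label{e2}
\end{gather}
Moreover, for $0<\ell\le1$,
\begin{equation}\label{e3}
2\Delta+\sigma(F)\le\sigma(f)+C\eta^{1/10},\quad\eta=\frac{d(\widetilde F,f)}\ell+\sup_{|w|\le\ell}\|f(\cdot+w)-f\|_1 .
\end{equation}
\end{lemma}

\pf We have
\[
\Delta-N\|F-\Op f\|_{HS}^2=\int f\,(f-f*k_\eps)\ \in\ \big[0,\|f-f*k_\eps\|_1\big].
\]
Since $\|F-\Op f\|\le1/N$, this gives (\ref{e1}).

The spectral projector $\Pi$ of $|x|^2+|p|^2$ onto $[0,L^2]$ has rank at most $CL^6N$. Also $\|(I-\Pi)F\|_{tr}\le(\Tr(I-\Pi)F)^{1/2}\le C/L$, and likewise for $\Op f$. Thus
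\[
\|F-\Op f\|_{tr}\le CL^3\Delta^{1/2}+C/L .
\]
The choice $L=\Delta^{-1/8}$ gives the first part of (\ref{e2}).

Let $\Lambda$ be a measure on $\R^6\times[0,1]$ whose first marginal is Lebesgue measure, with $\int(1+|z|^2)u\,d\Lambda(z,u)\le C$. We have $|\ent(u)-\ent(u')|\le C|u-u'|^{9/10}$. Apply H\"older's inequality with weights $\frac1{10},\frac7{10},\frac15$ to the functions $|u-f|^2$, $(1+|z|^2)|u-f|$ and $(1+|z|^2)^{-7/2}$. This yields
\begin{equation}\label{holder}
\int|\ent(u)-\ent(f(z))|\,d\Lambda\le C\Big(\int|u-f(z)|^2d\Lambda\Big)^{1/10}.
\end{equation}
Take $\Lambda$ to be $dz$ times the spectral measure of $NF$ in the vector $\varphi_z$. Then $\int\ent(u)\,d\Lambda=\sigma(F)$, and (\ref{holder}) gives the second part of (\ref{e2}).

For (\ref{e3}) we may assume $\eta\le1$, as the left side is bounded. Let $\chi_\ell$ be a standard even mollifier supported in $|z|\le\ell$, and put $g=\widetilde F*\chi_\ell$. Then $\|g-f\|_1\le C\eta$. The function $\psi(u)=\ent(u)+2u^2$ is concave on $[0,1]$. We apply Jensen's inequality twice (the first application is the Berezin-Lieb inequality), and then (\ref{holder}) with $u=g(z)$:
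\[
\sigma(F)+2N\Tr F^2\le\int\psi(\widetilde F)\le\int\psi(g)\le\sigma(f)+2\int f^2+C\eta^{1/10}.
\]
Finally,
\[
\Delta-N\Tr F^2+\int f^2=2\int f(f-g)+2\int(f*\chi_\ell-f)\widetilde F\le C\eta .
\]
The last two displays give (\ref{e3}). \eop

\noindent{\bf Proof of Proposition~\ref{closure}}:\quad
Put $\theta=(1+\CC(D_N))/N$. We may assume $\theta\le1$, and we set $L=\theta^{-1/(2n)}$ and $M=\lceil LN\rceil$. Let $\nu_1\ge\nu_2\ge\cdots$ be the eigenvalues of $ND_{N:1}$, and let $\Pi$ project onto the first $M$ eigenvectors. Comparison with a spectral projector of $|x|^2+|p|^2$ gives $\Tr(I-\Pi)D_{N:1}\le CL^{-1/3}$. Hence compression by $\Pi^{\otimes n}$ changes each of the positive operators $D_{N:n}$ and $D_{N:1}^{\otimes n}\Sigma_n$ by at most $C_nL^{-1/6}$ in trace norm.

Regard $D_N$ as a state on Fock space. The Jordan-Wigner transformation writes this space as a tensor product of two-dimensional modes, one for each eigenvector. Let $\Gamma_k$ be the restriction of $D_N$ to the first $k$ modes. The $k$th mode alone has the state $\omega_k={\rm diag}(1-\nu_k,\nu_k)$. Put
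\[
\Theta_k=(\Gamma_k-\Gamma_{k-1}\otimes\omega_k)\otimes\omega_{k+1}\otimes\cdots\otimes\omega_M,\qquad\Omega=\omega_1\otimes\cdots\otimes\omega_M .
\]
Then $\sum_k\Theta_k=\Gamma_M-\Omega$. Pinsker's inequality and subadditivity give
\begin{equation}\label{pinsker}
\sum_{k\le M}\|\Theta_k\|_{tr}^2\le2\sum_{k\le M}\big(S(\Gamma_{k-1})+\ent(\nu_k)-S(\Gamma_k)\big)\le2\,\CC(D_N).
\end{equation}

Let $a_k$ annihilate the $k$th mode, and put $P=1-2a_k^*a_k$ and $c=a_k+a_k^*$. The operator $\Theta_k+P\Theta_kP$ is diagonal in mode $k$, has zero partial trace over that mode, and commutes with the parity of the preceding modes. Conjugation by $c$ therefore changes its sign. So the sum of $U\Theta_kU^*$ over $U\in\{1,P,c,cP\}$ vanishes, and for any operator $O$,
\begin{equation}\label{twirl}
|\Tr\Theta_kO|\le C\|\Theta_k\|_{tr}\big(\|[a_k,O]\|+\|[a_k,O^*]\|\big).
\end{equation}

Let $B$ act on $({\rm Ran}\,\Pi)^{\otimes n}$, with $\|B\|\le1$, and take
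\[
O=\sum B_{i_1\dots i_n,\,j_1\dots j_n}\,a_{i_1}^*\cdots a_{i_n}^*a_{j_n}\cdots a_{j_1}.
\]
The operator $Q=[a_k,O]$ is normally ordered, with $n-1$ creators and $n$ annihilators. Its kernel $b$ has operator norm at most $n$. Put $Q^*Q+QQ^*$ in normal order. The terms without contractions cancel, because $Q$ is odd. Every other term is an $l$-body operator with $l\le2n-2$. Up to permutations, its kernel is a composition of $b\otimes I$ and $b^*\otimes I$, so it has norm at most $n^2$. On $M$ modes, such a term has norm at most $n^2M^l$. Hence $\|Q\|\le C_nM^{n-1}$, and the same holds with $O^*$ in place of $O$.

By (\ref{pinsker}) and (\ref{twirl}),
\[
|\Tr(\Gamma_M-\Omega)O|\le C_nM^{n-1/2}\,\CC(D_N)^{1/2}.
\]
Now $\Tr\Gamma_MO=\frac{N!}{(N-n)!}\Tr BD_{N:n}$, while Wick's rule gives $\Tr\Omega O=N^n\Tr BD_{N:1}^{\otimes n}\Sigma_n$. Divide by $N^n$ and take the supremum over $B$. The result is
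\[
\|D_{N:n}-D_{N:1}^{\otimes n}\Sigma_n\|_{tr}\le C_n\big(L^{n-1/2}\theta^{1/2}+N^{-1}+L^{-1/6}\big)\le C_n\theta^{1/(12n)}.
\]
\eop

\section{Proof of the theorems}

\noindent{\bf Proof of Theorem~\ref{vlasov}}:\quad
For a minimizer in (\ref{W}), each of the quantities $1-|\pi|$, $\int|v-v'|\,d\pi$ and $\lambda\int|q-q'|\,d\pi$ is at most $W$. For regular $Z$, inequality (\ref{LW}) and Lemma~\ref{force} therefore give
\[
{\cal L}W\le C\lambda W+C\lambda^2\delta .
\]
For other $Z$ we have ${\cal L}W\le\lambda+C\eps^{-2}$. By Lemma~\ref{regular}, these contribute at most $C\lambda\eps$ to (\ref{master}). Adding Lemma~\ref{err}, we find
\[
\frac d{dt}\int Wm\le C\lambda\int Wm+C\lambda^2\delta+CR^3\eps\log N .
\]
Put $d_m(t)=\int d(\mu_Z,f(t))\,m(t,Z)\,dZ$. Gronwall's inequality and (\ref{Wd}) yield
\begin{equation}\label{gronwall}
d_m(t)\le e^{C\lambda}\big(d_m(0)+\delta+\tau_R+R^3\eps\log N\big)\qquad(0\le t\le T).
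\end{equation}

In case (A), both sides are continuous functions of $D_N(0)$ in the trace norm, and $C$ does not depend on the state. So (\ref{gronwall}) extends to every fermionic density. Choosing $\delta$ as in the theorem proves (\ref{rate}).

In case (B), convexity gives $d(\widetilde F(t),f(t))\le d_m(t)$. For $N$ independent samples from a law on $\R^6$ with bounded second moment, the expected $1$-Wasserstein distance between the empirical measure and the law is at most $CN^{-1/6}$ \cite[Theorem~1]{FG}. Hence $d_m(0)\le d(\widetilde F(0),f_0)+CN^{-1/6}$, and the statement for TDHF follows.

For the last assertion, work at time $0$. Put $\mu=\widetilde D_{N:1}$ and $\beta_N=\|D_{N:2}-D_{N:1}^{\otimes2}\Sigma_2\|_{tr}$. The Husimi function of $D_{N:1}^{\otimes2}U_{(12)}$ is nonnegative, with integral $\Tr D_{N:1}^2\le1/N$. So, for every Borel set $B$, the variance of $\mu_Z(B)$ is at most $\beta_N+2/N$. Cover $\{|z|\le L\}$ by $CL^{12}$ cubes of side $1/L$, and match mass within each cube. This gives
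\begin{equation}\label{initial}
d_N(0)\le d(\mu,f_0)+\frac CL+CL^{12}\Big(\beta_N+\frac1N\Big)^{1/2}+\mu\{|z|>L\}.
\end{equation}
Slater closure and a weak profile thus imply $d_N(0)\to0$. With $R=N^{1/60}$ we get $\delta\to0$, and hence $d_N(t)\to0$. So $\mu_Z\to f(t)$ in probability, which is equivalent to the convergence of all the marginals \cite[Proposition~I.2.2]{Sz}. \eop

\noindent{\bf Proof of Theorem~\ref{main}}:\quad
By Proposition~\ref{closure}, the initial sequence has Slater closure. It has weak profile $f_0$, because
\[
d(\widetilde D_{N:1}(0),f_0)\le\|D_{N:1}(0)-\Op f_0\|_{tr}+C\eps .
\]
Since $d(\widetilde D_{N:1}(t),f(t))\le d_N(t)$, Theorem~\ref{vlasov} and (\ref{initial}) show that
\[
\xi_N:=\sup_{t\le T}\Big(d(\widetilde D_{N:1}(t),f(t))+d(\widetilde F^{(N)}(t),f(t))\Big)\longrightarrow0 .
\]
The map $t\mapsto f(t)$ is continuous into $L^1$. We can therefore choose $\ell=\ell_N\to0$ so that
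\[
\eta_N:=\frac{\xi_N}\ell+\sup_{t\le T}\ \sup_{|w|\le\ell}\|f(t,\cdot+w)-f(t)\|_1\longrightarrow0 .
\]
By (\ref{e1}), (\ref{e2}) and the hypotheses, we also have
\[
\theta_N:=\CC(D_N(0))/N+|\sigma(D_{N:1}(0))-\sigma(f_0)|\longrightarrow0 .
\]

The three entropies $S(D_N(t))$, $\sigma(F^{(N)}(t))$ and $\sigma(f(t))$ are constant in time. Consequently
\[
\sigma(D_{N:1}(t))\ge\sigma(f(t))-\theta_N+\frac{\CC(D_N(t))}N,\qquad\sigma(F^{(N)}(t))\ge\sigma(f(t))-\theta_N .
\]
Lemma~\ref{moments} allows us to apply (\ref{e3}) at time $t$ to both operators. We obtain
\[
\Delta(D_{N:1}(t),f(t))+\Delta(F^{(N)}(t),f(t))+\frac{\CC(D_N(t))}N\le C\big(\theta_N+\eta_N^{1/10}\big).
\]
This proves entropic closure at time $t$, and Slater closure follows from Proposition~\ref{closure}. By (\ref{e2}), both $D_{N:1}(t)$ and $F^{(N)}(t)$ approach $\Op f(t)$ in the trace norm, uniformly on $[0,T]$. This proves (\ref{concl}).

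Now assume the quantitative hypotheses. Then $\theta_N$ is bounded by a negative power of $N$, by (\ref{e1}) and (\ref{e2}). The same is true of $\xi_N$. To see this, use Proposition~\ref{closure}, then (\ref{initial}) with $L=(\beta_N+1/N)^{-1/26}$, and then (\ref{rate}) with $R=N^{1/60}$. In the last step, $\tau_R\le CR^{-7}$ and the right side of (\ref{rate}) is at most $C\delta^{1/2}$. All these exponents depend only on $\gamma$.

It remains to estimate the translates of $f(t)$. For $\ell\le1/e$ we have $|E(t,q)-E(t,q')|\le C\log(1/\ell)(|q-q'|+\ell)$. Apply Gronwall's inequality to $\sqrt{\log(1/\ell)}\,|q-q'|+|v-v'|$ along two characteristics. It shows that
\[
|\Phi_t^{-1}(z+w)-\Phi_t^{-1}(z)|\le r:=C\ell^{1/2}\qquad(|w|\le\ell).
\]
For $|z'-z|\le r$ we have
\[
|f_0*\chi_r(z')-f_0(z)|\le Cr^{-6}\int_{|w'|\le2r}|f_0(z+w')-f_0(z)|\,dw' ,
\]
and also $\|f_0*\chi_r-f_0\|_1\le Cr^\gamma$. Since $\Phi_t$ preserves measure, it follows that $\|f(t,\cdot+w)-f(t)\|_1\le C\ell^{\gamma/2}$ for $|w|\le\ell$. Taking $\ell$ to be a small negative power of $N$ bounds $\eta_N$ by such a power, and the rate follows. \eop

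\section{Appendix: initial states and a counterexample}

\noindent{\bf Proof of Proposition~\ref{examples}}:\quad
For (b), we have $\sigma(f)=0$. So (\ref{e3}), with $\ell\to0$ slowly, shows that $\Delta(D_{N:1},f)$ and $\sigma(D_{N:1})$ tend to $0$. Now use (\ref{e2}) and $\CC(D_N)\le N\sigma(D_{N:1})$.

For (a), let $\nu_k$ be the eigenvalues of $N\Op f$. Occupy the eigenvectors independently with probabilities $\nu_k$, and let ${\cal N}$ be the number occupied. Its mean is the integer $N$, so $N$ is a most probable value \cite{Dar}. (For infinitely many modes, merge a tail into one mode and pass to the limit.) The variance is at most $N$, so ${\mathbb P}({\cal N}=N)\ge cN^{-1/2}$.

Condition on ${\cal N}=N$, and let $D_N$ be the resulting mixture of Slater determinants. Then $ND_{N:1}$ has the same eigenvectors, with eigenvalues $\nu_k'$ satisfying
\[
(1-\nu_k)\,\nu_k'\le\nu_k\,\frac{{\mathbb P}({\cal N}=N-1)}{{\mathbb P}({\cal N}=N)}\le\nu_k .
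\]
Thus $\nu_k'\le2\nu_k$, and $\MM(D_{N:1})\le2\MM(\Op f)$. The entropy of the conditioned law relative to the original one is
\[
\CC(D_N)+\sum_kh(\nu_k'|\nu_k)=-\log{\mathbb P}({\cal N}=N)\le C\log N ,
\]
where $h(u|u')\ge(u-u')^2/(2u+2u')$ is the binary relative entropy. Hence $\CC(D_N)\le C\log N$. By Cauchy-Schwarz, $\|D_{N:1}-\Op f\|_{tr}\le C(N^{-1}\log N)^{1/2}$. \eop

The last result shows that the theorem of \cite{BGGM} cannot be carried over to our scaling with its hypotheses unchanged.

\begin{proposition}\label{counter}
Let $\kappa\ne0$. There are $t_*>0$, a smooth compactly supported admissible solution $g$ of {\rm(\ref{VP})}, and solutions $D_N(t)$ of {\rm(\ref{vN})} with bounded moments, such that

{\rm(i)} $\{D_N(0)\}$ has entropic closure and weak profile $g(0)$;

{\rm(ii)} $\{D_N(t_*)\}$ has Slater closure and profile $g(t_*)$;

{\rm(iii)} the TDHF solution equal to $D_{N:1}$ at one of the times $0,t_*$ stays a positive distance from $D_{N:1}$ at the other, in the trace norm, as $N\to\infty$.
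\end{proposition}

By time reversal, the data in (ii) also give a counterexample forward in time.

\medskip
\pf Call a function {\it invariant} if it is unchanged by the simultaneous action of $O(3)$ on $q$ and $v$. Choose an invariant probability density $g(0)\le1/2$ in $C_c^\infty$. We require that it be positive exactly on an open ball about $0$, and that $\int q\cdot v\,g(0)\ne0$. The solution $g$ is smooth and invariant. Its field is radial, and $\partial_tE=-4\pi\kappa j$ with $j=\int vg\,dv$.

Let $\Phi_{s,t}$ be the flow from time $t$ to time $s$. Put $\phi(z)=q\cdot v$ and $Q_\theta=\phi\circ\Phi_{\theta,\theta+t_*}$. Locally in $C^1$,
\[
b:=\partial_\theta Q_\theta\big|_{\theta=0}=4\pi\kappa t_*\,q\cdot j(0,q)+O(t_*^2).
\]
The function $q\cdot j(0,q)$ vanishes at $0$ but not identically. So for small $t_*$ there is a nonempty invariant open set $U$ on which $\nabla b\ne0$ and $g(t_*)>0$. Fix a nonzero invariant $\zeta\in C_c^\infty(\Phi_{0,t_*}U)$ with $0\le\zeta\le g(0)/2$.

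Let $\varsigma$ be the sign of the third component of $q\times v$, which is conserved by the flow. For small $\theta\ge0$ and $\ell>0$, put
\[
f^{\theta,\ell}(t)=g(\theta+t)+\big(\zeta\,\varsigma\cos(\phi/\ell)\big)\circ\Phi_{\theta,\theta+t}.
\]
The last term changes sign when $v$ is rotated by the angle $\pi$ about $q$, so its spatial density vanishes. Thus $f^{\theta,\ell}$ is an exact admissible solution of (\ref{VP}), and it satisfies (\ref{H}). Let $h_n(t)$ be the average of $f^{\theta,\ell}(t)^{\otimes n}$ over $\theta\in[0,\theta_0]$. We let $\ell\to0$ first, and then $\theta_0\to0$.

At time $0$ we have $\|f^{\theta,\ell}(0)-f^{0,\ell}(0)\|_1\le C\theta_0$. Hence $h_1(0)\to g(0)$ weakly, and
\[
\int h_1(0)^2\longrightarrow\int g(0)^2+\tfrac12\int\zeta^2 .
\]

At time $t_*$ we claim that $h_n(t_*)\to g(t_*)^{\otimes n}$ in $L^1$. Expand the product and freeze the amplitudes at $\theta=0$, at a cost $O(\theta_0)$. Each term other than $g(t_*)^{\otimes n}$ then contains the $\theta$-average of $\exp(i\sum_{k\in J}\pm Q_\theta(z_k)/\ell)$. Here $J$ is nonempty and $z_k\in U$ for $k\in J$. Where $|\sum_{k\in J}\pm b(z_k)|>C\theta_0$, the phase is not stationary, and this average tends to $0$ with $\ell$. The rest of the support has measure tending to $0$ with $\theta_0$, because $\nabla b\ne0$ on $U$. This proves the claim.

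For fixed $\theta_0$ and $\ell$, approximate the $\theta$-average by a finite Riemann sum, still denoted $h_n$. For each node take the sequence of Proposition~\ref{examples}(a) with profile $f^{\theta,\ell}(0)$, and let $D_N(0)$ be the average of these states. The moments are bounded uniformly in all the parameters. Apply Theorem~\ref{main} at each node and use the linearity of (\ref{vN}). For $t=0$ and $t=t_*$ this gives
\[
\Big\|D_{N:n}(t)-\Big(\int h_n(t,Z)\,|\varphi_Z\rangle\langle\varphi_Z|\,dZ\Big)\Sigma_n\Big\|_{tr}\longrightarrow0 .
\]
Concavity of $S$, together with (\ref{e1}), (\ref{e2}) and (\ref{holder}), gives $\limsup_N\CC(D_N(0))/N\le C\theta_0^{1/10}$.

A diagonal choice of the parameters now produces a sequence satisfying (i) and (ii), for which
\[
N\Tr D_{N:1}(0)^2-N\Tr D_{N:1}(t_*)^2\longrightarrow\tfrac12\int\zeta^2>0 .
\]
The TDHF equation conserves $N\Tr F^2$, and this functional is $2$-Lipschitz in the trace norm on admissible operators. This proves (iii). \eop

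\end{document}
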